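\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\de}{\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\title[Multi-population dynamics with label switching at contact]{Long-time Boltzmann--Grad limit of multi-population dynamics with label switching at contact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
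We study $N$ agents in $\R^d$, $d\ge2$, whose labels record a population and a velocity. Labels switch at Poisson times, according to the global state of the system, and whenever two agents reach distance $\ep$, with $N\ep^{d-1}=1$. We prove that the empirical measure converges to the solution of a Boltzmann equation with a mean-field transition term, on every time interval on which this solution is bounded. The outcome of an encounter is required to have a bounded density. No smallness, conservation law or reversibility is assumed. The proof uses no expansion in collision trees: molecular chaos follows from velocity averaging, applied to the conditional laws of the single agents. For some leader-follower and epidemic models the limit holds for all times and data of any size.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kinetic theory has two classical ways of replacing a large particle system by a PDE. In the mean-field limit, which goes back to Kac and McKean (see \cite{Sz}), each particle feels all the others weakly. In the Boltzmann--Grad limit \cite{La} it feels only those that it touches, finitely many per unit time, and each of them strongly. Both pictures are now widely used for agents in biology and in the social sciences.

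Such agents often belong to several populations and can pass from one to another. A general mean-field theory for this situation was built by Morandotti and Solombrino \cite{MS}, using tools from evolutionary games \cite{AFMS} and recovering the leader-follower limit of \cite{ABRS}. There, the transition rates are Lipschitz functions of the empirical measure. In the same spirit, reactions with a fixed range and a rate of order $1/N$ per pair are treated in \cite{LLN,ILS}.

In many of the motivating applications, however, a label changes because two agents meet. This is the case for chemical reactions, for contagion \cite{PS}, for the exchange of opinions \cite{To,DMPW} and for the alignment of self-propelled particles \cite{BDG}. These phenomena are described by Boltzmann-type equations, with label switching \cite{LT}, which rest on the assumption that agents about to meet are independent. The purpose of this paper is to prove this assumption, for long times, in a model where encounters are decided by the motion and labels act back on the motion. Agent $i$ has a position $x_i$ and a label $u_i=(h_i,v_i)$, where $h_i$ is its population, and
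\begin{itemize}
\item it moves according to $\dot x_i=v_i$;
\item at rate $\alpha$ it draws a new label from a density $J_{\Psi^N}$, which depends on the empirical measure $\Psi^N=\frac1N\sum_i\delta_{(x_i,u_i)}$;
\item when it comes to distance $\ep=N^{-1/(d-1)}$ from another agent, each of the two draws a new label from a density $p$, which depends on both old labels and on the direction of contact.
\end{itemize}
The expected limit is
\begin{equation}\label{eq}
\partial_tf+v\cdot\nabla_xf=Q(f,f)+\alpha\Big(\int_UJ_{f_t}(\cdot\,|x,u)f(t,x,u)\,\de u-f\Big),
\end{equation}
where $Q$ is the Boltzmann operator \eqref{Q}, which is local in $x$. Our main result, Theorem~\ref{main}, states that $\Psi^N_t$ converges to $f_t$ as long as $f$ stays bounded.

The length of the time interval is the main issue. Lanford's method \cite{La,GST} reaches a fraction of the mean free time, or all times for a small cloud in vacuum \cite{IP}. For elastic hard spheres, Deng, Hani and Ma \cite{DHM} reached the whole lifespan of a regular solution, through an elaborate cumulant expansion. Long-time results are also known in one dimension \cite{RT}, for pure annihilation \cite{MT}, for Brownian particles \cite{HR,Ha}, and for spheres which, when in range, interact only with a vanishing probability \cite{Re}. With finitely many velocities the limit can fail \cite{U}. To our knowledge, no long-time result was available in dimension $d\ge2$ for general interaction rules between ballistic agents that act at every contact, with or without a mean-field term.

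The proof has two parts. In the first, we condition on the whole history except the current label of one agent. The conditional law is the law from which that label was drawn, restricted to the velocities that would have met nobody. This is a version of the Georgii--Nguyen--Zessin formula \cite{NZ}. We sum these laws over the agents and obtain a random kinetic density $g^N$, and we show that the rate of encounters is the Boltzmann expression in $g^N$. The density $g^N$ oscillates at the scale $\ep$, but it solves a transport equation with a bounded source. Velocity averaging \cite{GLPS} then gives the strong compactness needed to pass to the limit. (Averaging lemmas were first used for a particle limit, in a different way, in \cite{Re}.) In the second part, we discard the agents that switch twice in quick succession, together with everyone they meet afterwards. We never describe their motion: we only show that their number grows at a bounded exponential rate.

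The noise in the outcome of an encounter may be as small as one wishes, but it is fixed and it is essential. Thus Theorem~\ref{main} does not contain \cite{DHM}. Also, the global state affects the velocity of an agent only at its switching times, and not continuously as in \cite{MS}. We obtain no rate of convergence.

Section~\ref{sec:prel} fixes the notation and proves the averaging lemma. Section~\ref{sec:model} contains the model, the main theorem and its proof. Section~\ref{sec:LF} deals with leaders and followers and gives a condition for global validity. Section~\ref{sec:other} treats an epidemic model.

\section{Preliminaries}\label{sec:prel}

\subsection{Basic notation}
Let $d\ge2$. We denote by $\BB$ the closed unit ball of $\R^d$ and by $\Sp$ the unit sphere, with surface measure $\de\omega$. We set $r_\pm=\max\{\pm r,0\}$. For a measure $\mu$, we write $\|\mu\|$ for its total variation and $\langle\psi,\mu\rangle=\int\psi\,\de\mu$. Densities are identified with measures, and $\mathcal W_1$ is the Kantorovich--Rubinstein distance.

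\subsection{Functional setting}
The space of labels is $U=\{1,\dots,H\}\times\BB$, with elements $u=(h,v)$. The measure $\de u$ is the product of the counting and Lebesgue measures, multiplied by the constant $c_U$ that makes it a probability, and $|F|$ is the measure of $F\subset U$. The state space is $Y=\R^d\times U$. We set
\[
\kappa(u,u_*,\omega)=((v-v_*)\cdot\omega)_-\le2 .
\]

A \emph{bounded kernel} is a measurable family $g(t,x;\de u)$ of nonnegative measures on $U$, with bounded mass and compact support in $(t,x)$. We identify it with the measure $g(t,x;\de u)\,\de x\,\de t$, and we put $g_\varphi(t,x)=\int\varphi(u)g(t,x;\de u)$. In particular, $g_1$ is its spatial density. We associate with $g$ the measures
\[
\cQ_\ep(g)=\kappa(u,u_*,\omega)\,g(t,x+\ep\omega;\de u)\,g(t,x;\de u_*)\,\de\omega\,\de x\,\de t,\qquad\cQ(g)=\cQ_0(g).
\]
On every time interval,
\begin{equation}\label{Qlip}
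\|\cQ(g)-\cQ(g')\|\le2|\Sp|\,\|g_1+g'_1\|_\infty\|g-g'\|.
\end{equation}
Moreover, for equibounded kernels with a common compact support and for $\ep_n\to0$,
\begin{equation}\label{Qconv}
g^n_\varphi\to g_\varphi\text{ in }L^2\text{ for all }\varphi\in C(U)\quad\Longrightarrow\quad\cQ_{\ep_n}(g^n)\rightharpoonup\cQ(g).
\end{equation}
To see this, approximate the product of $\kappa$ and a test function by finite sums of functions $\varphi_0(t,x,\omega)\varphi_1(u)\varphi_2(u_*)$.

\subsection{Velocity averaging}
We need a form of the averaging lemma of \cite{GLPS} which allows kernels that are atomic in $v$.

\begin{lemma}\label{avg}
Let $g^n$ be bounded kernels on $\R^{1+d}$ with a common compact support. Assume that $(\partial_t+v\cdot\nabla_x)g^n$ are measures of equibounded total variation, and that for some $C$ and every closed cube $I\subset\R^d$
\begin{equation}\label{cube}
\limsup_{n\to\infty}\ \sup_{t,x}\ g^n(t,x;\{v\in I\})\le C\operatorname{vol}(I).
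\end{equation}
Then $(g^n_\varphi)$ is precompact in $L^2(\R^{1+d})$ for every $\varphi\in C(U)$.
\end{lemma}

\begin{proof}
Cover $\BB$ by disjoint cubes $I$ of small side $\delta$ and centers $v_I$. Let $g_I$ and $r_I$ be the integrals of $\varphi$ and $(v-v_I)\varphi$ against $g^n$ over $\{v\in I\}$. For large $n$ we have $|g_I|\le C\delta^d$ and $|r_I|\le C\delta^{d+1}$. The distributions
\[
m_I=\partial_tg_I+v_I\cdot\nabla_xg_I+\operatorname{div}_xr_I
\]
have a common compact support and are bounded both as measures and in $W^{-1,\infty}$. By Murat's lemma \cite{Mu}, such a sequence is precompact in $H^{-1}$.

Given a frequency $\zeta=(\tau,\xi)$, call $I$ resonant if $|\tau+v_I\cdot\xi|\le\sqrt\delta\,|\zeta|$. At most $C\delta^{1/2-d}$ cubes are resonant. By the Cauchy--Schwarz inequality, the sum of $\hat g_I$ over them has squared $L^2$ norm at most $C\delta^{1/2-d}\sum_I\|g_I\|_2^2\le C\delta^{1/2}$. For the other cubes, $|\hat g_I|\le\delta^{-1/2}(|\hat r_I|+|\hat m_I|/|\zeta|)$. Hence
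\[
\lim_{R\to\infty}\limsup_{n\to\infty}\|\widehat{g^n_\varphi}\|_{L^2(|\zeta|>R)}\le C(\delta^{1/4}+\delta^{1/2}).
\]
Since $\delta$ is arbitrary, the claim follows.
\end{proof}

\section{The abstract model}\label{sec:model}

We fix $\alpha\ge0$ and $L\ge1$, and we assume the following.
\begin{itemize}
\item[(p)] The function $p(u'|u,u_*,\omega)$ is continuous, bounded by $L$, and a probability density in $u'$.
\item[(J)] The function $J(u'|y,y')$, with $y,y'\in Y$, is continuous, bounded by $L$, and a probability density in $u'$. Moreover, $J(u'|y,y')\le L\,J(u'|y,y'')$ for all values of the arguments.
\item[(f)] The initial datum is $f^0(x,u)=\rho^0(x)p^0(u|x)$, where $\rho^0$ and $p^0(\cdot|x)$ are probability densities bounded by $L$, and $\rho^0$ has compact support.
\end{itemize}
As in \cite[Section~5.2]{MS}, the global state enters through a kernel:
\[
J_\Psi(u'|y)=\int_YJ(u'|y,y')\,\de\Psi(y').
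\]
With $\nu[f](x,u)=\iint\kappa(u,u_*,\omega)f(x,u_*)\,\de\omega\,\de u_*$, the collision operator is
\begin{equation}\label{Q}
Q(f,f)(x,u')=\iiint p(u'|u,u_*,\omega)\,\kappa\,f(x,u)f(x,u_*)\,\de\omega\,\de u\,\de u_*-(\nu[f]f)(x,u').
\end{equation}
A \emph{solution} on $[0,T]$ is a nonnegative, compactly supported $f\in L^\infty([0,T]\times Y)$ with $f_0=f^0$ which satisfies \eqref{eq}, integrated along characteristics.

\begin{proposition}\label{local}
There is $T_*\in(0,\infty]$ such that \eqref{eq} has a unique solution on $[0,T]$ for every $T<T_*$, and each $f_t$ is a probability density. If $T_*<\infty$, then $\|f_t\|_\infty$ is unbounded as $t\to T_*$.
\end{proposition}

\begin{proof}
Write \eqref{eq} as $\partial_tf+v\cdot\nabla_xf+(\nu[f]+\alpha)f=\mathcal G[f]$, where $\mathcal G$ is the sum of the two gain terms. Supports grow with speed at most $1$. On functions with a given compact support, $\nu$ and $\mathcal G$ preserve nonnegativity and are Lipschitz on bounded subsets of $L^\infty$. Solving the linear equation with $\nu$ and $\mathcal G$ frozen is therefore a contraction, for a time that depends only on the supremum and the support of the datum. The mass $m$ solves $\dot m=\alpha(m^2-m)$, so it stays equal to $1$.
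\end{proof}

We shall use the weak form of \eqref{eq}. Let $\cD=\partial_t+v\cdot\nabla_x$. For measures $A$ in the variables $(s,x,u,u_*,\omega)$ and $G$ in the variables $(s,x,u)$, set
\begin{align*}
\cJ_t(\psi;A,G,\Psi)={}&\int_{s\le t}\Big(\int\psi(s,x,u')p(u'|u,u_*,\omega)\,\de u'-\psi(s,x,u)\Big)\de A\\
&+\alpha\int_{s\le t}\Big(\int\psi(s,x,u')J_{\Psi_s}(u'|x,u)\,\de u'-\psi(s,x,u)\Big)\de G .
\end{align*}
Then a solution satisfies, for $\psi$ of class $C^1$,
\begin{equation}\label{weak}
\langle\psi_t,f_t\rangle-\langle\psi_0,f^0\rangle-\int_0^t\langle\cD\psi,f_s\rangle\,\de s=\cJ_t(\psi;\cQ(f),f,f).
\end{equation}

\subsection{The discrete problem and statement of the main result}
Let $N\ep^{d-1}=1$, and let $\theta_N>0$ tend to zero, at any speed. The initial states $(x_i,u_i)$, $i=1,\dots,N$, are independent with law $f^0$. Between switches, $\dot x_i=v_i$. An agent is \emph{ready} if at least a time $\theta_N$ has passed since its last switch, or since time $0$ if it has not switched yet. There are two kinds of switches.
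\begin{itemize}
\item Each agent has an independent Poisson clock of rate $\alpha$. At a \emph{ring}, it draws a new label from $J_{\Psi^N_{t-}}(\cdot|x_i,u_i)$.
\item Two ready agents have an \emph{encounter} when $x_i-x_j=\ep\omega$ with $\omega\in\Sp$ and $(v_i-v_j)\cdot\omega<0$. They draw new labels independently, from $p(\cdot|u_i,u_j,\omega)$ and $p(\cdot|u_j,u_i,-\omega)$.
\end{itemize}
Simultaneous switches, which have probability zero, are carried out in a fixed order, each agent switching at most once. The only role of $\theta_N$ is to prevent infinitely many encounters in finite time, as in the theory of granular gases \cite{LM}. The process is thus defined for all times.

\begin{theorem}\label{main}
Assume \emph{(p)}, \emph{(J)} and \emph{(f)}, and let $f$ be the solution to \eqref{eq}. Then, for every $T<T_*$,
\[
\lim_{N\to\infty}\E\sup_{t\in[0,T]}\mathcal W_1(\Psi^N_t,f_t)=0 .
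\]
\end{theorem}

Since the agents are exchangeable, it follows that the law of any $k$ of them at time $t$ converges weakly to $f_t^{\otimes k}$ (see \cite[Proposition~I.2.2]{Sz}).

For the rest of the section we fix $T<T_*$. The proof uses two parameters, $\eta\in(0,1)$ and an integer $K\ge3$, and $N$ is so large that $\ep,\theta_N<\eta$. Constants denoted by $C$ depend only on $d,H,L,\alpha,T$ and $f$. Constants denoted by $C_*$ may depend on all fixed parameters, including $\eta$ and $K$, but not on $N$. All agents stay in a fixed ball.

\subsection{Flights and their conditional laws}\label{sec:flights}
The \emph{flight} $b=(i,n)$ is the motion of agent $i$ between its $n$-th switch and the next one; for $n=0$ it starts at time $0$. It has a birth time $s_b$, a birth place $q_b$, and a label $u_b=(h_b,v_b)$, drawn from a density $p_b\le L$. We put $x_b(t)=q_b+(t-s_b)v_b$. The flight is \emph{active} at time $t$ if it is born before $t$ and has not ended before $t$. It is \emph{old} if $t-s_b\ge\eta$, and \emph{young} otherwise.

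The initial flights are \emph{good}. A switch is \emph{regular} if the flights that it ends, one or two, are all good and old. Flights born at regular switches are good, and all others are \emph{bad}. An agent is bad if its current flight is bad, and in that case it stays bad forever.

Let $B^N$ be the sum of $\frac1N\delta_{(s_b,q_b)}$ over the good flights. Choose a Lipschitz function $k$ on $\R^{1+d}$ such that
\[
s^{-d}\one_{\{s\ge\eta,\ |x|\le s\}}\le k(s,x)\le s^{-d}\one_{\{s\ge\eta/2,\ |x|\le2s\}} .
\]
Then $\int k(s,x)\,\de x\le c_0:=2^d\operatorname{vol}(\BB)$. Set
\[
\gamma_f=\int(\nu[f]+\alpha)f\,\de u,\qquad M=1+c_0(L+T\|\gamma_f\|_\infty).
\]
Let $\sigma$ be the minimum of $T$, of the first time at which the total number of rings exceeds $(\alpha T+1)N$, and of the first time at which
\begin{equation}\label{stop}
\sup_x\int k(t-s,x-q)\,\de B^N(s,q)=M.
\end{equation}
Integrating in $x$, we see that at most $CN$ good flights are born before $\sigma-\eta$. At most $N$ more are born in $(\sigma-\eta,\sigma]$. Hence
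\begin{equation}\label{count}
\text{at most $CN$ good flights are born in }[0,\sigma].
\end{equation}
For $t\le\sigma$, we denote by $\cO_t$ the set of good, old flights that are active at time $t$. For $t>\sigma$ we set $\cO_t=\emptyset$.

\medskip\noindent\emph{Freezing.}
Let $\PP_0$ be the probability under which the initial positions, the clocks and all the labels $u_{(i,n)}$ are independent, the labels having law $\de u$. The history of the system is a deterministic function of these variables. The true law of the history before a stopping time $t\le T$ is $W_t\PP_0$, where $W_t=\prod_{s_b<t}p_b(u_b)$.

Let $S$ be a set of flights of distinct agents. In the \emph{$S$-frozen system}, an agent stops taking part in switches at the birth of its flight in $S$. From then on, it enters $\Psi^N$ as a fixed point $y_\partial\in Y$. Quantities computed in this system carry a superscript $S$, or $b$ if $S=\{b\}$. Its law $\PP^S$ is given by the weights $W^S_t=\prod_{b\notin S,\,s_b<t}p^S_b(u_b)$. Under $\PP^S$ the labels $u_b$, $b\in S$, are uniform and independent of the history. Freezing a flight changes nothing up to its birth.

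Suppose that all flights of $S$ are active at time $t\le\sigma$. Then all the other flights, their status and the event $\{t\le\sigma\}$ are the same as in the $S$-frozen system. By (J), changing the state of one agent multiplies $J_{\Psi^N}$ by $1+O(1/N)$, and there are at most $CN$ rings before $t$. Therefore, on this event,
\begin{equation}\label{freeze}
W_t=\Lambda\,W_t^S\prod_{b\in S}p_b^S(u_b),\qquad C^{-|S|}\le\Lambda\le C^{|S|}.
\end{equation}
This also holds when $t\le\sigma$ is a stopping time. For $S=\{b\}$ and $u_b=u$ we write $\Lambda=\Lambda_b(t,u)$. It is a product of one factor $1+O(1/N)$ for each ring in $(s_b,t)$.

\medskip\noindent\emph{Conditional laws.}
Let $F_b(t)$ be the set of labels $u$ for which the straight motion from $(s_b,q_b)$ with velocity $v$ would have no encounter before $t$ with the other agents of the $b$-frozen system. It decreases with $t$. Fix a nondecreasing Lipschitz function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and define
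\[
z_b=\int_{F_b(t)}p_b\,\de u,\qquad\chi_b=\chi(Kz_b),\qquad
\Gamma_b(t,u)=\chi_b\,\frac{p_b(u)\Lambda_b(t,u)\one_{F_b(t)}(u)}{\int_{F_b(t)}p_b\Lambda_b\,\de u'} .
\]
These quantities do not depend on $u_b$, and $\Gamma_b\le C\chi_b/z_b\le CK$. Transporting $\Gamma_b$ along straight lines gives the kernel
\[
\Gamma_b(t,x;\de u)=\frac{c_U}{(t-s_b)^d}\sum_{h=1}^H\Gamma_b(t,(h,v))\,\delta_{(h,v)}(\de u),\qquad v=\frac{x-q_b}{t-s_b},
\]
which is zero if $|v|>1$. The central object of the proof is
\[
g^{N,K}(t,x;\de u)=\frac1N\sum_{b\in\cO_t}\Gamma_b(t,x;\de u).
\]
To \emph{resample} an active flight $b$ means to replace $u_b$ by another label $u\in F_b(t)$. We write $\Xi^{b\to u}$ for the resulting value of a quantity $\Xi$.

\begin{lemma}\label{res}
Let $\Xi(t)$ and $\Xi_j(t)$ be bounded and determined by the history before time $t$. Then
\begin{equation}\label{gnz}
\E\big[\one_{\{b\in\cO_t\}}\chi_b\,\Xi\big]=\E\Big[\one_{\{b\in\cO_t\}}\int\Xi^{b\to u}\,\Gamma_b(t,u)\,\de u\Big].
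\end{equation}
Moreover, let $\mathcal E_b=\chi_b(t)\Xi_j(t)$ if $b\in\cO_t$ ends at time $t$ in an encounter with agent $j$, and $\mathcal E_b=0$ if there are no such $t$ and $j$. Then
\begin{equation}\label{flux}
\E\,\mathcal E_b=\frac1N\,\E\int_0^T\!\one_{\{b\in\cO_t\}}\sum_j\iint\kappa(u,u_j,\omega)\,\Xi_j^{b\to u}\,\Gamma_b(t,x_j+\ep\omega;\de u)\,\de\omega\,\de t,
\end{equation}
where $j$ runs over the other agents that are ready at time $t$.
\end{lemma}

\begin{proof}
Fix all the variables except $u_b$. The event $\{b\in\cO_t\}$ is the intersection of $\{u_b\in F_b(t)\}$ with an event which does not involve $u_b$. By \eqref{freeze} and Fubini's theorem we get \eqref{gnz}.

The velocities with which $b$ touches agent $j$ are parametrized by
\begin{equation}\label{param}
(t,\omega)\mapsto v=\frac{x_j(t)+\ep\omega-q_b}{t-s_b},\qquad\de v=\frac{\ep^{d-1}|(v-v_j)\cdot\omega|}{(t-s_b)^d}\,\de\omega\,\de t,
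\end{equation}
where $x_j$ is the trajectory in the $b$-frozen system. Almost surely, distinct flights have distinct velocities, so simultaneous contacts correspond to a null set of $(t,\omega)$. The contact at $(t,\omega)$ ends the flight exactly when it is incoming, $j$ is ready, $u\in F_b(t)$, and the clock has not rung. Its weight is $W^b_t\,p_b(u)\Lambda_b(t,u)$. We change variables by \eqref{param}, and then multiply and divide by $\int_{F_b(t)}p_b\Lambda_b$. The product of this integral with $W_t^b$ is the integral of $W_t$ over $\{u_b\in F_b(t)\}$. Since $\ep^{d-1}=1/N$, this gives \eqref{flux}.
\end{proof}

The next lemma says that, on average, a few flights have little influence on the conditional law of another one.

\begin{lemma}\label{infl}
Let $b\in\cO_t$, let $S\subset\cO_t\setminus\{b\}$ have a fixed cardinality $m$, and set $\delta^S_b=|F^S_b\setminus F_b|+1/N$. Then
\begin{gather}
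(1-C_*/N)z_b\le z_b^S\le z_b+C_*\delta_b^S,\qquad|\chi_b^S-\chi_b|\le C_*\delta_b^S,\label{infl1}\\
|\Gamma_b^S-\Gamma_b|\le C_*\big(\delta_b^S+\one_{F_b^S\setminus F_b}\big),\qquad\sum_{|S|=m}\delta_b^S\le2N^{m-1}.\label{infl2}
\end{gather}
\end{lemma}

\begin{proof}
Freezing $S$ removes $m$ obstacles, so that $F_b\subset F_b^S$. It multiplies $p_b$ by $1+O(1/N)$. Each factor of $\Lambda_b$ has the form $(J'+J_1/N)/(J'+J_2/N)$, where $J'$ is the contribution of the other agents. By (J), the numbers $J',J_1,J_2$ are comparable; if they vanish, the factor is read as $1$. Freezing $S$ deletes at most $m$ factors and changes each of the others by $O(N^{-2})$. Hence $\Lambda_b^S=\Lambda_b(1+O(1/N))$. Since $\chi_b$ vanishes when $z_b\le1/K$, the pointwise estimates follow.

For $u\notin F_b$, choose one flight $c$ which the motion with label $u$ would encounter. Then $u\in F_b^S$ forces $c\in S$, which holds for at most $N^{m-1}$ sets $S$. Integrating in $u$ gives the last estimate.
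\end{proof}

\begin{lemma}\label{tame}
The expected number of flights $b$ such that $b\in\cO_t$ and $\chi_b(t)<1$ for some $t$ is at most $CN/K$.
\end{lemma}

\begin{proof}
The function $z_b$ is nonincreasing and starts from $1$. It is continuous, because the velocities that produce a contact at a given time form a null set. Let $\tau$ be the first time at which $z_b=2/K$. A flight as in the statement is good, is active at $\tau\le\sigma$, and has $u_b\in F_b(\tau)$. By \eqref{freeze}, the probability of this is at most
\[
C\,\E^b\big[\one_{\{b\text{ good},\ \tau\le\sigma\}}z_b(\tau)\big]\le\frac{2C}K\,\PP(b\text{ good},\ s_b\le\sigma).
\]
We sum over $b$ and use \eqref{count}.
\end{proof}

We now compare $g^{N,K}$ with the actual agents and with the actual encounters. Let $A^N$ be the sum of $\frac1N\delta_{(t,x_a,u_b,u_a,\omega)}$ over the ordered pairs $(b,a)$ of flights that have a regular encounter at some $t\le\sigma$, where $x_b-x_a=\ep\omega$. By \eqref{count}, $\|A^N\|\le C$.

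\begin{proposition}\label{fact}
\emph{(i)} For every $t$ and every $\psi\in C(Y)$ with $|\psi|\le1$,
\[
\E\Big|\frac1N\sum_{b\in\cO_t}\chi_b\,\psi(x_b,u_b)-\iint\psi\,g^{N,K}(t,x;\de u)\,\de x\Big|^2\le\frac{C_*}N .
\]

\emph{(ii)} Let $\Xi(t,x,u,u_*,\omega)$ be determined by the history before $t$, with $|\Xi|\le1$. If $\Xi$ changes by at most $C_*/N$ when a flight of $\cO_t$ is resampled, then
\[
\Big|\E\int\Xi\,\de A^N-\E\int\Xi\,\de\cQ_\ep(g^{N,K})\Big|\le\frac CK+\frac{C_*}N .
\]

\emph{(iii)} Let $0\le\Xi^{ab}\le\Xi\le1$ be such functions, where we only assume that $\Xi^{ab}$ does not change when $a$ or $b$ is resampled. If the atom of $A^N$ given by $(b,a)$ is weighted by $\Xi^{ab}$, the expected total weight is at most $\E\int\Xi\,\de\cQ_\ep(g^{N,K})+C/K+C_*/N$.
\end{proposition}

\begin{proof}
(i) The quantity to be estimated is $\frac1N\sum_{b\in\cO_t}X_b$, where
\[
X_b=\chi_b\psi(x_b,u_b)-\int\psi(q_b+(t-s_b)v,u)\,\Gamma_b(t,u)\,\de u .
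\]
For $a\ne b$, the variable $X_a^b$ does not depend on $u_b$, so $\E[\one_{\{a,b\in\cO_t\}}X_a^bX_b]=0$ by \eqref{gnz}. Since $|X_a-X_a^b|\le C_*\delta_a^b$, the claim follows from \eqref{infl2}.

(ii) By \eqref{infl1}, $1-\chi_b\chi_a^b\le(1-\chi_b)+(1-\chi_a)+C_*/N$. A flight has at most one encounter. By Lemma~\ref{tame}, we can therefore multiply the atom given by $(b,a)$ by $\chi_b\chi_a^b$, with an error of at most $C/K+C_*/N$. The factor $\chi_a^b$ does not depend on $u_b$. So \eqref{flux} gives, up to $C_*/N$,
\[
\frac1{N^2}\,\E\int_0^T\sum_{a\ne b\in\cO_t}\chi_a^b\iint\kappa(u,u_a,\omega)\,\Xi(t,x_a,u,u_a,\omega)\,\Gamma_b(t,x_a+\ep\omega;\de u)\,\de\omega\,\de t .
\]
Two straight motions that are in incoming contact at time $t$ were farther apart at all earlier times. Hence the labels $u$ which contribute do not lie in $F_b^a\setminus F_b$. By Lemma~\ref{infl} we can replace $\Gamma_b$ by $\Gamma_b^a$, and $\chi_a^b$ by $\chi_a$, with a total error of at most $C_*/N$. Now $\Gamma_b^a$ does not depend on $u_a$, and \eqref{gnz} for the flight $a$ gives, again up to $C_*/N$,
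\[
\frac1{N^2}\,\E\int_0^T\sum_{a\ne b\in\cO_t}\int\kappa\,\Xi\ \Gamma_b^a(t,x+\ep\omega;\de u)\,\Gamma_a(t,x;\de u_*)\,\de\omega\,\de x\,\de t .
\]
Since $\Gamma_a(t,x;U)\le C_*$ and $\int|\Gamma_b^a-\Gamma_b|\,\de u\le C_*\delta_b^a$, we can change $\Gamma_b^a$ back to $\Gamma_b$ at a cost $C_*/N$. The terms $a=b$ can be added at the same cost, and this proves (ii).

(iii) The same computation applies term by term, and we use $\Xi^{ab}\le\Xi$ at the end.
\end{proof}

\subsection{A priori estimates}
Let $\bar\rho(t)=\sup_xg_1^{N,K}(t,x)$. By \eqref{stop}, $\bar\rho\le CKM$. We need a bound which does not depend on $K$.

\begin{proposition}\label{dens}
There is a constant $C$, independent of $\eta$ and $K$, such that $\E(\bar\rho(t)-C)_+\to0$ as $N\to\infty$, for every $t$.
\end{proposition}

\begin{proof}
Fix $x$. Put $w_b=k(t-s_b,x-q_b)$ if $b$ is good, and $w_b=0$ otherwise. Then
\[
g_1^{N,K}(t,x)\le C\,D(x),\qquad D(x)=\frac1N\sum_{b\in\cO_t}\frac{\chi_bw_b}{z_b}.
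\]
The function $D$ is bounded by $C_*$, is $C_*$-Lipschitz, and is supported in a fixed ball. It is thus enough to prove that, for every $x$ and $n$,
\begin{equation}\label{moment}
\limsup_{N\to\infty}\E D(x)^n\le(CM)^n,
\end{equation}
with $C$ independent of $n$. Indeed, letting $n\to\infty$ in Markov's inequality gives $\PP(D(x)>2CM)\to0$, and one concludes with a finite net of points $x$.

In the expansion of $D(x)^n$, the terms with repeated flights contribute at most $C_*/N$. By Lemma~\ref{infl},
\[
\E D(x)^n\le\frac{n!}{N^n}\sum_{|S|=n}\E\Big[\one_{\{S\subset\cO_t\}}\prod_{b\in S}\frac{w_b}{z_b^{S\setminus\{b\}}}\Big]+\frac{C_*}N .
\]
On $\{S\subset\cO_t\}$ we have $u_b\in F_b^{S\setminus\{b\}}$ for each $b\in S$. We apply \eqref{freeze} and integrate over these labels, which cancels the denominators. The expectation is therefore at most $C^n\,\E^S[\one_{\{t\le\sigma\}}\prod_{b\in S}w_b]$.

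Order the flights by birth time, breaking ties by index, and denote this order by $\prec$. Put $R_b=NM-\sum_{c\preceq b}w_c$ and $\tilde w_b=w_b\one_{\{R_b\ge0\}}$. These are determined at the birth of $b$, and $\tilde w_b=w_b$ on $\{t\le\sigma\}$ by \eqref{stop}. In every frozen system, comparison with an integral gives
\[
\sum_{b\succ c}\tilde w_b\frac{R_b^m}{m!}\le\frac{(R_c)_+^{m+1}}{(m+1)!}.
\]
Write $S=\{b_1\prec\dots\prec b_n\}$. Freezing $b_n$ changes nothing up to its birth. We may therefore unfreeze it, and then sum over $b_n$ inside the expectation, using the last inequality with $m=0$. Repeating this for $b_{n-1},\dots,b_1$, we get $\sum_S\E^S\prod_{b\in S}\tilde w_b\le(NM)^n/n!$. This proves \eqref{moment}.
\end{proof}

\begin{proposition}\label{bad}
Let $\beta^N(t)$ be the fraction of bad agents at time $t\wedge\sigma$. Then $\limsup_N\E\beta^N(T)\le C\eta$.
\end{proposition}

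\begin{proof}
An agent becomes bad either because an old good flight meets a bad agent, or at a switch that ends a young good flight. Below, $o(1)$ refers to $N\to\infty$ with $\eta$ and $K$ fixed.

{\it Step 1: old flights that meet bad agents.} Apply \eqref{flux} with $\Xi_j=\one_{\{j\text{ bad}\}}$ and sum over $b$. By Lemma~\ref{tame} and Proposition~\ref{dens}, the expected number of these encounters up to time $t$, divided by $N$, is at most
\[
\frac CK+C\int_0^t\E[\bar\rho(s)\beta^N(s)]\,\de s\le\frac CK+C\int_0^t\E\beta^N(s)\,\de s+o(1).
\]

{\it Step 2: flights that end young.} Define
\[
V(t,x)=\frac1N\sum_j|x_j(t)-x|^{1-d}\,\one_{\{|x_j(t)-x|\le3\eta\}},\qquad\text{so that}\quad\int V(t,x)\,\de x=C\eta .
\]
Let $S$ consist of one initial flight, or of the one or two flights born at a regular switch. Let $s$ be their birth time, and let $V'$ be $V$ without the agents of $S$. We claim that, given the past, the probability that some flight of $S$ ends young in $[0,\sigma]$ is at most
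\begin{equation}\label{young}
C\eta+C\sum_{b\in S}\min\{1,V'(s,q_b)\}.
\end{equation}

Rings contribute at most $2\alpha\eta$. Two flights of $S$ start at distance $\ep$, so they cannot have an incoming contact at a later time. Until the first of them ends, the other agents move as in the $S$-frozen system, where they do not depend on the labels of $S$. Let agent $j$ be at distance $R$ from $q_b$ at time $s$. It cannot touch $b$ before time $s+(R-\ep)/2$, and it cannot touch $b$ while $b$ is young if $R>3\eta$. If $R\ge2\ep$, then by \eqref{param} the velocities $v_b$ which lead to a contact have measure at most
\[
C\ep^{d-1}\int_{R/4}^\infty r^{-d}\,\de r=\frac CNR^{1-d},
\]
whatever $j$ does. For $R<2\ep$ this bound is trivial. Summing over $j$ and using \eqref{freeze}, we obtain \eqref{young}.

We now sum \eqref{young} over all such $S$, take expectations, and divide by $N$. The first term gives $C\eta$, by \eqref{count}. In the second term, the initial flights give $C\eta$, since the initial positions are independent with bounded density. The function $V'$ does not change when the flights ended by the switch are resampled. Hence, by \eqref{gnz} and Lemma~\ref{tame}, the flights born at rings give at most
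\[
\frac CK+\alpha\,\E\int_0^T\bar\rho\int V\,\de x\,\de t .
\]
By Proposition~\ref{fact}(iii), with $\Xi=\min\{1,V(t,x+\ep\omega)\}$, those born at encounters give at most
\[
\frac CK+C\,\E\int_0^T\bar\rho^2\int V\,\de x\,\de t+o(1).
\]
By Proposition~\ref{dens}, the total is at most $C\eta+C/K+o(1)$.

{\it Step 3: conclusion.} Each switch makes at most two agents bad. Thus
\[
\E\beta^N(t)\le C\eta+\frac CK+o(1)+C\int_0^t\E\beta^N(s)\,\de s .
\]
We apply Gronwall's lemma. Since $\beta^N$ does not depend on $K$, we can then let $K\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We fix $\eta$ until the last step, and we restrict $B^N$ to the times $s\le\sigma$.

\medskip
{\it Step 1: compactness.} Let $G^N=\frac1N\sum_{b\in\cO_t}\delta_{(x_b(t),u_b)}\,\de t$. The random objects
\[
\sigma,\quad\beta^N(T),\quad A^N,\quad B^N,\quad G^N,\quad\Psi^N_t\,\de t,\quad(g^{N,K})_{K\ge3}
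\]
take values in compact sets, for the weak topology of measures. Every sequence of values of $N$ has a subsequence along which they converge in law. By Skorokhod's theorem we may assume that they converge almost surely, to $\bar\sigma$, $\beta$, $A$, $B$, $g$, $\Psi_t\,\de t$ and $(g^K)$. After a further extraction, the countably many error terms below that vanish in probability also vanish almost surely.

By Proposition~\ref{bad}, $\E\beta\le C\eta$. By Proposition~\ref{fact}(i) and Lemma~\ref{tame}, we have $g^K\le g$ and $\E\|g-g^K\|\le C/K$. By Proposition~\ref{dens}, $g^K_1\le C$. Hence $g$ is a bounded kernel, with
\begin{equation}\label{gbound}
g_1\le C\qquad\text{almost surely}.
\end{equation}

\medskip
{\it Step 2: the births have a bounded density.} By Proposition~\ref{dens}, there is a constant $C'$, independent of $\eta$ and $K$, such that the $(t,x)$-marginal of $\cQ_\ep(g^{N,K})$ has density at most $C'$, up to an error which vanishes in expectation, uniformly in $x$. For a nonnegative $\varphi\in C_c(\R^{1+d})$, put
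\[
X_t=\int_{s<t}\varphi\,\de A^N-C'\int_0^t\!\!\int\varphi\,\de x\,\de s .
\]
This process has bounded variation and jumps of order $1/N$, so that
\[
(X_T)_+^2\le2\int_0^T(X_t)_+\,\de X_t+O(1/N).
\]
Resampling an active flight does not change $X_t$. Proposition~\ref{fact}(ii), applied to a multiple of $(X_t)_+\varphi$, gives $\limsup_N\E(X_T)_+^2\le C_\varphi/K$. Since $K$ is arbitrary, the $(t,x)$-marginal of $A$ has density at most $C'$, almost surely.

The births at regular rings differ from the $(t,x)$-marginal of $\alpha G^N$ by a martingale of variance $O(1/N)$. Therefore
\begin{equation}\label{births}
B=\delta_0\otimes\rho^0+\gamma(t,x)\,\de x\,\de t,\qquad0\le\gamma\le C,
\end{equation}
where $\gamma$ is the $(t,x)$-marginal of $A$ plus $\alpha g_1$.

\medskip
{\it Step 3: molecular chaos.} We claim that $A=\cQ(g)$ almost surely. First we check that, for fixed $K$, Lemma~\ref{avg} applies to $g^{N,K}$ almost surely.

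The functions $\chi_b$ and $\one_{F_b}$ are monotone in time, and $\log\Lambda_b$ has variation at most $C$. The denominator of $\Gamma_b$ is at least $1/(CK)$ where $\chi_b>0$. Hence $t\mapsto\one_{\{b\in\cO_t\}}\Gamma_b(t,u)$ has variation at most $C_*$, for each $b$ and $u$. By \eqref{count}, $\cD g^{N,K}$ is a measure of total variation at most $C_*$. Next, for a closed cube $I$,
\[
g^{N,K}(t,x;\{v\in I\})\le CK\int_{s\le t-\eta}(t-s)^{-d}\,\one_{\{x-q\in(t-s)I\}}\,\de B^N(s,q).
\]
The integrand is bounded and upper semicontinuous in $(t,x,s,q)$. By weak convergence and \eqref{births}, the upper limit of the supremum in $(t,x)$ is at most $CK\operatorname{vol}(I)$, which is \eqref{cube}. Lemma~\ref{avg} and \eqref{Qconv} now give
\begin{equation}\label{strong}
\cQ_\ep(g^{N,K})\rightharpoonup\cQ(g^K)\qquad\text{almost surely}.
\end{equation}

Let $\varphi(t,x,u,u_*,\omega)$ be continuous and bounded. Let $\vartheta_\lambda$ be a smooth approximate identity on $\R^{1+d}$, supported in $\{t>0\}$, and set
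\[
X^{N,\lambda}_t=\int_{s<t}\varphi\,\de\big(A^N-\cQ(\vartheta_\lambda*G^N)\big).
\]
This process is determined by the history before $t$. It is bounded by a constant $C_{\lambda,\varphi}$, and resampling a flight changes it by at most $C_{\lambda,\varphi}/N$. By Proposition~\ref{fact}(ii),
\[
\limsup_{N\to\infty}\Big|\E\int X_t^{N,\lambda}\varphi\,\de\big(A^N-\cQ_\ep(g^{N,K})\big)\Big|\le\frac{C_{\lambda,\varphi}}K .
\]
By Step 2, $X^{N,\lambda}$ converges uniformly in time to the continuous process $X^\lambda$ defined in the same way from $A$ and $g$. We let $N\to\infty$, using \eqref{strong}, and then $K\to\infty$, using \eqref{Qlip}. This gives
\[
\E\int_0^TX_t^\lambda\,\de X_t=0,\qquad\text{where}\quad X_t=\int_{s<t}\varphi\,\de\big(A-\cQ(g)\big).
\]
By \eqref{gbound} and \eqref{Qconv}, $X^\lambda\to X$ uniformly and boundedly as $\lambda\to0$. The process $X$ is Lipschitz, so $\E X_T^2=2\,\E\int_0^T X_t\,\de X_t=0$. The claim follows by letting $\varphi$ range over a countable dense set.

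\medskip
{\it Step 4: comparison with $f$.} Let $\psi$ be of class $C^1$. We sum the increments of $\psi$ along the trajectories of the agents, as long as they are good, and we compensate the regular rings and the draws of new labels. For $t<\sigma$ we obtain
\begin{multline}\label{weakN}
\Big|\langle\psi_t,\Psi^N_t\rangle-\langle\psi_0,\Psi^N_0\rangle-\int_0^t\langle\cD\psi,\Psi^N_s\rangle\,\de s-\cJ_t(\psi;A^N,G^N,\Psi^N)\Big|\\
\le C\beta^N(T)\big(\|\psi\|_\infty+\|\cD\psi\|_\infty\big)+o(1).
\end{multline}
Here $o(1)$ consists of a term $O(\ep)$ and of martingales of variance $O(1/N)$, by \eqref{count}. It is thus uniform in $t$.

For $\psi^0\in C^1(Y)$, the functions $t\mapsto\langle\psi^0,G^N_t\rangle$ have equibounded variation, again by \eqref{count}, so they converge in $L^1(0,T)$. This allows us to pass to the limit in the term of $\cJ_t$ that is bilinear in $(G^N,\Psi^N)$. By Step 3,
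\[
\cJ_t(\psi;A^N,G^N,\Psi^N)\to\cJ_t(\psi;\cQ(g),g,\Psi)\qquad\text{uniformly in }t .
\]
So \eqref{weakN} holds for the limit objects, for almost every $t<\bar\sigma$ and, by density, for all $\psi$. We subtract \eqref{weak} and choose $\psi(s,x,u)=\psi^0(x+(t-s)v,u)$ with $|\psi^0|\le1$, for which $\cD\psi=0$. By \eqref{Qlip} and \eqref{gbound},
\[
\|\Psi_t-f_t\|\le C\beta+C\int_0^t\big(\|g_s-f_s\|+\|\Psi_s-f_s\|\big)\,\de s .
\]
The agents not counted in $G^N$ are bad or young. By \eqref{births}, $\|\Psi_t-g_t\|\le\beta+C\eta+\one_{\{t\le\eta\}}$ for almost every $t<\bar\sigma$. Gronwall's lemma yields
\begin{equation}\label{close}
\int_0^{\bar\sigma}\big(\|g_t-f_t\|+\|\Psi_t-f_t\|\big)\,\de t\le C(\beta+\eta).
\end{equation}
Inserting this in \eqref{weakN} and \eqref{weak}, for $\psi$ independent of time, we get
\begin{equation}\label{unif}
\limsup_{N\to\infty}\ \sup_{t<\sigma}|\langle\psi,\Psi^N_t-f_t\rangle|\le C\|\psi\|_{C^1}(\beta+\eta).
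\end{equation}

\medskip
{\it Step 5: removal of the stopping time and conclusion.} By Step 3 and \eqref{close}, $\gamma-\gamma_f$ has norm at most $C(\beta+\eta)$ in $L^1((0,\bar\sigma)\times\R^d)$. It is also bounded by $C$. Splitting the integral at $\bar\sigma-s=\lambda$, and recalling the definition of $M$, we find for all $x$ and all $\lambda>0$
\[
\int k(\bar\sigma-s,x-q)\,\de B(s,q)\le M-1+C\lambda+C\lambda^{-d}(\beta+\eta).
\]
Hence there is $c>0$, independent of $\eta$, such that the supremum of the left-hand side is smaller than $M$ if $\beta+\eta<c$. In that case \eqref{stop} cannot hold at time $\sigma$ for large $N$, because the function in \eqref{stop} converges uniformly. The probability of more than $(\alpha T+1)N$ rings tends to zero. Therefore
\[
\limsup_{N\to\infty}\PP(\sigma<T)\le\PP(\beta+\eta\ge c)\le C\eta .
\]
Together with \eqref{unif}, and since the initial sequence was arbitrary, this gives
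\[
\limsup_{N\to\infty}\E\sup_{t\le T}|\langle\psi,\Psi^N_t-f_t\rangle|\le C\|\psi\|_{C^1}\eta .
\]
The left-hand side does not depend on $\eta$, so it is zero. All the measures are supported in a fixed compact set, on which the $1$-Lipschitz functions vanishing at a given point have a finite uniform net of $C^1$ functions. The theorem follows.\qed

\section{A leader-follower dynamics}\label{sec:LF}

Let $H=2$, the two populations being the followers $\mathsf F$ and the leaders $\mathsf L$. At a ring, an agent changes population with a probability that depends on its position and on the distributions of leaders and followers, as in \cite{ABRS,MS}. At an encounter it may be recruited by its partner, and it draws a velocity near the compromise $(1-\mu_{hh_*})v+\mu_{hh_*}v_*$, as in \cite{To,BDG,DMPW}. The weights $\mu_{hh_*}\in[0,1]$ are arbitrary, so the influence of leaders on followers need not be reciprocal. Any continuous noise density on $\BB$, however concentrated, gives a kernel that satisfies (p). Theorem~\ref{main} then derives the corresponding Boltzmann system on the whole lifespan of its solution.

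As for the classical Boltzmann equation, we do not know in general whether $T_*=\infty$. The next condition guarantees it for data of any size.

\begin{proposition}\label{global}
Assume that there is a continuous $m\colon U\to(0,\infty)$ such that, for all $u',u_*\in U$,
\begin{equation}\label{G}
\iint p(u'|u,u_*,\omega)\,\kappa(u,u_*,\omega)\,m(u)\,\de u\,\de\omega\le m(u')\int\kappa(u',u_*,\omega)\,\de\omega .
\end{equation}
Then $T_*=\infty$.
\end{proposition}

\begin{proof}
Let $\phi=f/m$ and $\Phi(t)=\|\phi_t\|_\infty$. By \eqref{G}, the gain term in \eqref{Q} is at most $\Phi\,m\,\nu[f]$. Hence
\begin{equation}\label{maxp}
\cD\phi\le\nu[f](\Phi-\phi)+C\Phi,
\end{equation}
where $C$ depends only on $\alpha$, $L$ and $m$. The function $e=\phi-\Phi(0)\mathrm e^{Ct}$ satisfies $\cD e+\nu[f]e\le(\nu[f]+C)\|e_+\|_\infty$, and $e\le0$ at time $0$. By Gronwall's lemma, $e\le0$ on every interval on which $f$ is bounded. We conclude by Proposition~\ref{local}.
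\end{proof}

Condition \eqref{G} holds with equality for the scattering rule
\begin{equation}\label{scat}
p(u'|u,u_*,\omega)=\one_{\{h'=h\}}\frac{|v'-v_*|\,m(u')}{n_{h'}(v_*)},\qquad n_h(v_*)=c_U\int_\BB|v-v_*|\,m(h,v)\,\de v .
\end{equation}
Here $m(h,\cdot)$ is an arbitrary velocity profile for population $h$. For instance, leaders may prefer one direction while followers prefer none.

\begin{cor}
Assume \emph{(J)} and \emph{(f)}, and let $p$ be given by \eqref{scat}. Then the conclusion of Theorem~\ref{main} holds for every $T>0$.
\end{cor}

\section{Further applications}\label{sec:other}

Condition \eqref{G} is not needed if the changes of population at encounters go in one direction. As an example, consider susceptible, infected and recovered agents, $h\in\{\mathsf S,\mathsf I,\mathsf R\}$. A susceptible agent who encounters an infected one becomes infected with a given probability. No other change of population occurs at encounters. Once the new population $h'$ is decided, the new label has density $|v'-v_*|m(u')/n_{h'}(v_*)$ on $\{h'\}\times\BB$. At a ring, the only possible change of population is from $\mathsf I$ to $\mathsf R$, and the new label may depend on the global state through any kernel satisfying (J). In contrast with the kinetic model of \cite{PS}, the state of health acts on the motion: infected agents may, for instance, move more slowly.

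\begin{cor}
For this model and every datum satisfying \emph{(f)}, the conclusion of Theorem~\ref{main} holds for every $T>0$.
\end{cor}

\begin{proof}
Let $\phi_h$ be the restriction of $f/m$ to population $h$, and let $\Phi_h=\|\phi_h\|_\infty$. As in \eqref{maxp},
\begin{align*}
\cD\phi_{\mathsf S}&\le\nu[f](\Phi_{\mathsf S}-\phi_{\mathsf S})+C\Phi_{\mathsf S},\\
\cD\phi_{\mathsf I}&\le\nu[f](\Phi_{\mathsf I}-\phi_{\mathsf I})+C(1+\Phi_{\mathsf S})\Phi_{\mathsf I},\\
\cD\phi_{\mathsf R}&\le\nu[f](\Phi_{\mathsf R}-\phi_{\mathsf R})+C(\Phi_{\mathsf I}+\Phi_{\mathsf R}).
\end{align*}
The comparison argument of Proposition~\ref{global} bounds $\Phi_{\mathsf S}$, $\Phi_{\mathsf I}$ and $\Phi_{\mathsf R}$, in this order, on every finite interval. Hence $T_*=\infty$.
\end{proof}

\end{document}
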